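\documentclass[11pt]{amsart}

\usepackage{amsfonts,mathrsfs,amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\Real}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
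\newcommand{\ee}{\mathbf{e}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\y}{\langle y\rangle}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\allowdisplaybreaks

\begin{document}

\title{Non-uniqueness of Schr\"odinger Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite energy solutions of the Schr\"odinger flow from $\Real^m$ to the round sphere, the undamped Landau--Lifshitz equation, are not unique in any dimension $m\ge3$. One initial map gives rise to a continuum of solutions which are smooth for positive time, conserve the energy, and are continuous in $H^\si$ for every $\si<m/2$. The same holds for the hyperbolic plane when $3\le m\le 9$. The solutions branch off an expanding self-similar solution, whose instability we prove without numerical input.
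\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a Riemannian manifold and $N$ a K\"ahler manifold with complex structure $J$. The Hamiltonian flow of the Dirichlet energy $E(u)=\frac12\int_M|\n u|^2$ is the Schr\"odinger flow of Ding--Wang \cite{DW1} and Terng--Uhlenbeck \cite{TU}. In terms of the tension field $\tau(u)$, its Cauchy problem reads
\begin{equation}\label{e:sch}
\left\{\begin{aligned}
\p_t u&=J(u)\tau(u),\\
u(0)&=u_0.
\end{aligned}\right.
\end{equation}
The basic example is $M=\Real^m$, $N=\Sph$. It is the Landau--Lifshitz equation of a ferromagnet,
\begin{equation}\label{e:LL}
\p_tu=u\times\Delta u=\dv(u\times\n u).
\end{equation}

The divergence form of (\ref{e:LL}) makes sense for all maps of finite energy. Sulem, Sulem and Bardos \cite{SSB} used it in 1986 to construct a global weak solution for every initial map of finite energy, and such a solution can be chosen with $E(u(t))\le E(u_0)$; see also \cite{AS}. Regular solutions exist locally in time for general targets \cite{DW2,Mc}. They are global for data small in the critical space $\dot H^{m/2}$ \cite{BIKT,Li}, and they may blow up when $m=2$ \cite{MRR,P}.

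The known uniqueness theorems in higher dimensions require much more than finite energy. McGahagan \cite{Mc} compared two solutions on $\Real^m$ by parallel transport. Song and Wang \cite{SW} developed this into an intrinsic method on complete manifolds, and proved uniqueness of solutions which are bounded in $W^{2,2}\cap\dot W^{1,\infty}\cap\dot W^{2,\infty}$ or, for $m\geq3$, in $W^{[m/2]+1,2}\cap\dot W^{1,\infty}\cap\dot W^{2,m}$. Later results include uniqueness in $H^2$ on the plane \cite{Sh} and well-posedness in $H^\si$, $\si>(m+1)/2$, for maps from flat tori of dimension $m\ge3$ to $\Sph$ \cite{TZ}. For weak solutions there is the weak--strong uniqueness theorem of Dumas and Sueur \cite{DS}. In the negative direction, Alouges and Soyeur \cite{AS} proved non-uniqueness when Gilbert damping is added to (\ref{e:LL}). Their argument depends on the dissipation.

To our knowledge, it has remained open whether the weak solutions of (\ref{e:LL}) which obey the energy inequality are unique. We show that they are not when $m\ge3$. Uniqueness is not restored by requiring conservation of energy, smoothness for $t>0$, and every Sobolev regularity below the critical one.

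We realize $\Sph$ and $\Hyp$ in $\Real^3$ as the unit sphere and the upper unit hyperboloid. For $\Hyp$ the flow is (\ref{e:LL}) with the Lorentzian cross product. A \emph{solution} is a solution of (\ref{e:LL}) in the sense of distributions. Let $o=(0,0,1)$, and let $w=(u^1+iu^2)/(1+u^3)$ be the stereographic coordinate centered at $o$. Put
\[
\sS=\{u:\Real^m\to N \text{ bounded} \mid u-o\in H^\si \text{ for all } 0\le\si<m/2\},
\]
with the topology given by these $H^\si$ norms. For $m\ge3$ they include the $H^1$ norm. Fix a smooth radial function $\chi:\Real^m\to[0,1]$ which equals $1$ for $|x|\le2$ and is supported in $|x|<3$.

\begin{thm}\label{t:main1}
Suppose $N=\Sph$ and $m\ge3$, or $N=\Hyp$ and $3\le m\le9$. For every sufficiently large $\be>0$ there are $T>0$ and $c\in\mathbb C\setminus\{0\}$, with $c\to0$ as $\be\to\infty$, such that the following holds. For the initial map given in the coordinate $w$ by
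\begin{equation}\label{e:data}
u_0(x)=c\,\chi(x)\,|x|^{-2i\be},
\end{equation}
the Schr\"odinger flow (\ref{e:sch}) has pairwise distinct solutions $u_\ep\in C([0,T],\sS)$, $\ep\in[0,1]$. Each of them is smooth on $(0,T]\times\Real^m$ and satisfies
\begin{equation}\label{e:props}
E(u_\ep(t))=E(u_0),\qquad \norm{\n u_\ep(t)}_{L^\infty}\le Ct^{-1/2},\qquad 0<t\le T.
\end{equation}
\end{thm}

The map (\ref{e:data}) is singular at the origin. Branching can also occur for a smooth initial map.

\begin{thm}\label{t:main2}
Suppose $N=\Sph$ and $m\ge3$. There are $0<T_1<T_2$ and a smooth initial map in $\sS$ with bounded gradient for which (\ref{e:sch}) has a continuum of solutions in $C([0,T_2],\sS)$. All of them conserve the energy and are smooth for $t\neq T_1$.
\end{thm}

\begin{rem}
For $N=\Sph$, each solution can be continued by the construction of \cite{SSB,AS}. Hence global weak solutions with $E(u(t))\le E(u_0)$ are not unique. By the scaling $u(\ell^2t,\ell x)$, the initial map in Theorem~\ref{t:main1} can be made arbitrarily close to $o$ in $L^\infty\cap H^\si$, for any given $\si<m/2$. Thus the small data theory in $\dot H^{m/2}$ has no counterpart with unconditional uniqueness in any $H^\si$, $1\le\si<m/2$.
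\end{rem}

\begin{rem}
Composition with a holomorphic totally geodesic immersion takes solutions to solutions. It keeps the $u_\ep$ distinct, since the distance between two of them takes arbitrarily small positive values. So uniqueness fails for all Hermitian symmetric targets of compact type when $m\ge3$. When $3\le m\le9$ it fails for all complete non-flat Hermitian locally symmetric targets, including closed hyperbolic surfaces. We do not treat $\Hyp$ with $m\ge10$, or general K\"ahler targets.
\end{rem}

Both theorems are proved in Section~\ref{s:proof}. The plan is the one proposed by Jia and \v Sver\'ak \cite{JS} for the Navier--Stokes equations: find an expanding self-similar solution which is unstable in similarity variables, and localize it. This plan has been carried out for the forced Navier--Stokes equations \cite{ABC}, for the unforced ones with computer assistance \cite{HWY}, and for semilinear heat equations \cite{GHLL}. See \cite{GGM} for non-unique expanders of the harmonic map flow. Self-similar Schr\"odinger maps were studied in \cite{DTZ,GSZ}, and rotating ones in dimension one in \cite{GV}.

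Our self-similar solutions rotate about $o$ with angular velocity $\be/t$. As $\be\to\infty$ their core converges to a standing wave, which we show to be unstable by a variational argument. On the sphere this is the transverse instability of a soliton \cite{ZR}. On the hyperbolic plane it comes from the equation $\Delta\vartheta+e^\vartheta=0$ below the Joseph--Lundgren dimension \cite{JL}. The unstable eigenvalue persists for large $\be$. This use of a large parameter is borrowed from Vishik \cite{V} and \cite{ABC}, but here the profiles solve the equation exactly and no force is needed.

The localization meets two difficulties which are absent from the parabolic problems. The nonlinearity loses a derivative, and the profile emits a wave with phase $|x|^2/4t$ which crosses the cutoff region at arbitrarily small times. We handle both by measuring regularity with vector fields under which this phase has bounded derivatives, and by using the local smoothing estimate of Kenig, Ponce and Vega \cite{KPV}. As in \cite{Mc,SW}, nearby maps are compared in a moving frame. We use the radially parallel frame of Chang, Shatah and Uhlenbeck \cite{CSU}, in which the linearized equation has no magnetic term.

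\section{Preliminaries}

Throughout, $m\ge3$, and $N$ is $\Sph$ or $\Hyp$, with curvature $\ka=1$ or $\ka=-1$ respectively.

\subsection{Schr\"odinger flow near a radial map}\label{s:frame}

The metric of $N$ is $4|dw|^2/(1+\ka|w|^2)^2$, and the flow is the equation
\begin{equation}\label{e:chart}
\cE(w):=i\big(\Delta w+\Gamma(w)\n w\cdot\n w\big)-\p_tw=0,\qquad \Gamma(w)=-\frac{2\ka\bar w}{1+\ka|w|^2}.
\end{equation}
The dot product is complex bilinear. Let $\cR_\varphi w=e^{i\varphi}w$ be the rotation about $o$ and $K=iw$ its Killing field. Put $h=(1-\ka|w|^2)/(1+\ka|w|^2)$ and $\Phi=\ka(1-h)\ge0$. These objects are smooth on all of $N$, and
\begin{equation}\label{e:killing}
\n_XK=hJX,\qquad JK=-\grad\Phi.
\end{equation}

Let $v(t,x)$ be a smooth map into $N$ which depends only on $t$ and $r=|x|$. It need not be a solution. Let $\ee$ be a smooth radial unit section of $v^*TN$ with $\n_r\ee=0$. Writing $\p_0=\p_t$, define complex functions $p_j$ and a real function $a$ by
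\[
\p_jv=2p_j\ee\quad(0\le j\le m),\qquad \n_t\ee=aJ\ee .
\]
Put $\pp=(p_1,\dots,p_m)=p\,x/r$ and $f=i\dv\pp-p_0$. Then $J\tau(v)-\p_tv=2f\ee$.

In the coordinate $w$ we have $\ee=\frac12(1+\ka|v|^2)e^{i\phi}$ for a real function $\phi$, and
\begin{equation}\label{e:phase}
\p_r\phi=-\im(\Gamma(v)\p_rv),\qquad a=\p_t\phi+\im(\Gamma(v)\p_tv).
\end{equation}
Cross differentiation gives $\p_ra=-4\ka\im(\bar pp_0)$. Substituting $p_0=i(\p_rp+\frac{m-1}rp)-f$, we get
\begin{equation}\label{e:curv}
\p_r\big(a+2\ka|p|^2\big)=-4\ka\Big(\frac{m-1}r|p|^2-\im(\bar pf)\Big).
\end{equation}

Let $g=g_{t,x}$ be the holomorphic isometry of $N$ with $g(0)=v$ and $g'(0)=2\ee$. We write maps near $v$ as
\[
u(t,x)=g_{t,x}(z(t,x)),\qquad |z|<1/2 .
\]
The Killing fields $X_j=(\p_jg)/g'$ are
\[
X_0(z)=p_0+iaz+\ka\bar p_0z^2,\qquad X_j(z)=p_j+\ka\bar p_jz^2\quad(1\le j\le m).
\]
Put $\Psi_j=\p_jz+X_j(z)$ and $\Psi=(\Psi_1,\dots,\Psi_m)$. Since $\Gamma(g)g'+g''/g'=\Gamma$, we have
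\[
\p_ju=g'(z)\Psi_j,\qquad \n_j\big(g'(z)\xi\big)=g'(z)\big(\p_j\xi+X_j'(z)\xi+\Gamma(z)\Psi_j\xi\big).
\]
Therefore $u$ solves the Schr\"odinger flow if and only if
\begin{equation}\label{e:z}
\p_tz=i\Delta z-iaz+2i\ka\big(|p|^2z-p^2\bar z\big)+f+\cN(z),
\end{equation}
where
\begin{equation}\label{e:N}
\cN(z)=\ka(i\dv\bar\pp-\bar p_0)z^2+2i\ka z\,\bar\pp\cdot(2\n z+\ka\bar\pp z^2)+2i\ka\bar z\Big(p^2-\frac{\Psi\cdot\Psi}{1+\ka|z|^2}\Big).
\end{equation}

\subsection{Similarity variables}

For $t>0$ let $s=\log t$, $y=x/\sqrt t$, $\rho=|y|$ and $\y=(1+\rho^2)^{1/2}$. We use the vector fields
\[
\p_s=t\p_t+\tfrac12x\cdot\n_x,\qquad \Omega_{jl}=y_j\p_{y_l}-y_l\p_{y_j},\qquad D_j=\y^{-1}\p_{y_j}=\frac{t}{\sqrt{t+r^2}}\,\p_{x_j}.
\]
A product of $|\al|$ of these fields is denoted by $Z^\al$. We write $Z_0^\al$ if only $\p_s$ and the $\Omega_{jl}$ occur, and $D^\al$ if only the $D_j$ occur. The commutator of $\p_s$ or $\Omega_{jl}$ with a field $D_i$ is a constant combination of $D_1,\dots,D_m$. So $Z^\al$ is a combination of products $D^{\al'}Z_0^{\al''}$ with $|\al'|+|\al''|\le|\al|$.

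For a positive weight $\varpi$, the notation $F=\cO(\varpi)$ means that $|Z^\al F|\le C_\al\varpi$ for \emph{every} $\al$ and for small $t$. On the shell $\Sigma=\{1/2\le r\le4\}$ we have $\y\approx t^{-1/2}$. There, functions which are smooth up to $t=0$ are $\cO(1)$, and $\n_x$ takes $\cO(t^b)$ to $\cO(t^{b-1})$. Since $\p_s$ commutes with $r\p_r$, a radial function $F$ on $\Sigma$ satisfies
\begin{equation}\label{e:integrate}
F=0\text{ for }r\le1\quad\text{and}\quad\p_rF=\cO(1)\qquad\Longrightarrow\qquad F=\cO(1).
\end{equation}

For functions of $y$ and $0\le\si\le m$ we put
\[
|F|_\si=\sum_{|\al|\le m}\norm{\y^\si D^\al F}_{L^2}.
\]
By a dyadic partition of unity, $|F|_\si$ is equivalent to an $\ell^2$ sum of fixed local norms with weights $2^{n\si}$. Hence these norms interpolate in $\si$. Clearly $|F|_m$ controls $y^{\al'}\p^{\al''}F$ in $L^2$ for $|\al'|+|\al''|\le m$. Interpolating between $\si=0$ and $\si=m$ gives
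\begin{equation}\label{e:Hs}
\norm{F(\cdot/\sqrt t)}_{H^\si}\le Ct^{(m-2\si)/4}|F|_\si,\qquad 0<t\le1.
\end{equation}

\subsection{Self-similar spirals}

Let $\be\in\Real$, with $\be>0$ if $\ka=-1$. By (\ref{e:killing}), the map
\[
u_*(t,x)=\cR_{-\be s}U(\rho)
\]
solves the flow if and only if
\begin{equation}\label{e:profile}
\n_\rho U'+\frac{m-1}\rho U'=\frac\rho2JU'-\be\grad\Phi(U).
\end{equation}
Along a solution of (\ref{e:profile}),
\begin{equation}\label{e:H}
\cH:=\tfrac12|U'|^2+\be\Phi(U)\qquad\text{satisfies}\qquad \cH'=-\frac{m-1}\rho|U'|^2 .
\end{equation}

\begin{lem}\label{l:profile}
For any value of $U(0)$, equation (\ref{e:profile}) has a unique solution on $[0,\infty)$ with $U'(0)=0$. It has bounded image, $U(|y|)$ is smooth on $\Real^m$, and
\begin{equation}\label{e:Y}
Y:=U'+\frac{2\be}\rho K(U)=O(\rho^{-3/2})\qquad(\rho\ge1).
\end{equation}
Consequently $\cR_{2\be\log\rho}U(\rho)$ converges to a point $c\in N$ at the rate $O(\rho^{-1/2})$. If $\ka=1$, then for each $\be$ every point of $\Sph$ occurs as $c$.
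\end{lem}

\begin{proof}
In a chart, (\ref{e:profile}) has the form $(\rho^{m-1}U')'=\rho^{m-1}F(\rho,U,U')$. Integrating twice gives a contraction in $C^1$ near $\rho=0$. This yields local existence, uniqueness and continuous dependence on the data and coefficients. The map $U(|y|)$ is a $C^1$ solution of an elliptic system, so it is smooth. By (\ref{e:H}), $U$ and $U'$ stay bounded, so the solution is global.

The right side of (\ref{e:profile}) is $\frac\rho2JY$. Using (\ref{e:killing}) we find
\[
\n_\rho Y+\frac{m-1}\rho Y=\Big(\frac\rho2+\frac{2\be h}\rho\Big)JY+\frac{K_1(U)}{\rho^2},\qquad K_1=2\be(m-2)K-4\be^2hJK.
\]
The field $\tilde Y=Y-2\rho^{-3}JK_1(U)$ satisfies the same equation with $O(\rho^{-3})$ in place of the last term. Hence $(\rho^{m-1}|\tilde Y|)'\le C\rho^{m-4}$, which gives (\ref{e:Y}). The curve $\cR_{2\be\log\rho}U$ has speed $|Y|$, so it converges at the stated rate.

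On $\Sph$ the constants are independent of $U(0)$, so $c$ depends continuously on $U(0)$. The map $U(0)\mapsto c$ fixes both poles and commutes with $\cR_\varphi$. It is therefore onto.
\end{proof}

We call $u_*$ a \emph{spiral} if $c\neq-o$, which is automatic on $\Hyp$. In this case we regard $c$ as a complex number, and we write $Q(\rho)$ for the coordinate $w$ of $U(\rho)$ when $\rho$ is large.

Given a smooth function $F(x)$ with values in the chart, there is a unique polynomial $\cT F=\sum_{j=0}^mt^jF_j(x)$ with $F_0=F$ and $\cE(\cT F)=O(t^m)$. Its coefficients are differential expressions in $F$, found recursively from (\ref{e:chart}). By the symmetries of (\ref{e:chart}),
\[
\cT\big(c|x|^{-2i\be}\big)=t^{-i\be}Q_0(\rho),\qquad Q_0(\rho)=\rho^{-2i\be}\Big(c+\sum_{j=1}^mc_j\rho^{-2j}\Big).
\]

\begin{lem}\label{l:tail}
For a spiral, the remainder $R=Q-Q_0$ satisfies $R^{(l)}=O(\rho^{l-m})$ as $\rho\to\infty$, for all $l\ge0$.
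\end{lem}

\begin{proof}
The function $Q$ solves
\[
Q''+\frac{m-1}\rho Q'+\Gamma(Q)Q'^2=\frac{i\rho}2\Big(Q'+\frac{2i\be}\rho Q\Big).
\]
So does $Q_0$, up to an error which is $O(\rho^{-2m-2})$ together with all its derivatives. By Lemma~\ref{l:profile}, $R=O(\rho^{-1/2})$ and $Q'+Q_0'=-4i\be Q/\rho+O(\rho^{-3/2})$. Moreover
\[
\Gamma(Q)Q'^2-\Gamma(Q_0)Q_0'^2=\Gamma(Q)(Q'+Q_0')R'+O(\rho^{-2}|R|),
\]
and $\Gamma(Q)Q$ is real. Subtracting the two equations, we see that $S=R'+2i\be R/\rho$ satisfies
\begin{equation}\label{e:S1}
S'=\Big(\frac{i\rho}2-\frac{m-1}\rho+\frac{ib(\rho)}\rho+O(\rho^{-3/2})\Big)S+O\big(\rho^{-2}|R|+\rho^{-2m-2}\big),
\end{equation}
with $b$ real and bounded. It follows that
\begin{equation}\label{e:S2}
\Big(\rho^{2i\be}\Big(R+\frac{2i}\rho S\Big)\Big)'=O\big(\rho^{-2}|S|+\rho^{-3}|R|+\rho^{-2m-3}\big).
\end{equation}

Suppose $R=O(\rho^{-d})$, where $0<d<m$ is not an integer, and let $d'=\min\{d+2,m\}$. Gronwall's inequality for $\rho^{m-1}|S|$ and (\ref{e:S1}) give $S=O(\rho^{1-d'})$. Integrating (\ref{e:S2}) from infinity then gives $R=O(\rho^{-d'})$. Starting from $d=1/2$, we reach $R=O(\rho^{-m})$ and $R'=O(\rho^{1-m})$ in finitely many steps. The remaining bounds follow by induction on $l$, by differentiating the equation for $R''$.
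\end{proof}

Choose a parallel unit field $\ee(\rho)$ along $U$, and write $U'=2q\ee$. We give $u_*$ the frame $\ee_*=d\cR_{-\be s}\ee(\rho)$, and mark the corresponding quantities of Section~\ref{s:frame} with a star. By (\ref{e:killing}),
\[
\sqrt t\,p_*=q,\qquad ta_*=-\be h(U).
\]
For large $\rho$, Lemma~\ref{l:tail} gives $R=\cO(\rho^{-m})$, $Q'=\cO(\rho^{-1})$ and $|Q|^2-|c|^2=\cO(\rho^{-2})$. By (\ref{e:phase}), $\phi_*+\be s$ is a function of $\rho$ with derivative $\cO(\rho^{-1})$, so $e^{i\phi_*}=\cO(1)$. With $\ga:=\be h(c)$, we conclude that on all of $\Real^m$
\begin{equation}\label{e:star}
\sqrt t\,\pp_*=\cO(\y^{-1}),\qquad ta_*+\ga=\cO(\y^{-2}).
\end{equation}

\subsection{The linearized operator}

For $v=u_*$, the linear part of (\ref{e:z}) becomes $\p_sz=\cL z$ in similarity variables, where $\cL=\cL_0+\cV$ and
\begin{equation}\label{e:L}
\cL_0=\tfrac12y\cdot\n+i\Delta+i\ga,\qquad \cV z=i(\be h(U)-\ga)z+2i\ka\big(|q|^2z-q^2\bar z\big).
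\end{equation}
By (\ref{e:star}), the coefficients of $\cV$ are smooth, radial and $\cO(\y^{-2})$. The operator $\cL$ is only real linear. In spectral statements we let it act on the complexification of $L^2(\Real^m,\Real^2)$, so that the factor $i$ in (\ref{e:L}) is a real $2\times2$ matrix.

The operator $\cL_0$, on its maximal domain, generates the group
\begin{equation}\label{e:group}
e^{s\cL_0}F(y)=e^{i\ga s}\big(e^{i(e^s-1)\Delta}F\big)(e^{s/2}y),
\end{equation}
and $e^{ms/4}e^{s\cL_0}$ is unitary. For $s\ge0$ and $0\le\si\le m$ we also have
\begin{equation}\label{e:weighted}
\norm{\y^\si e^{s\cL_0}F}_{L^2}\le Ce^{(2\si-m)s/4}|F|_\si .
\end{equation}
For $\si=m$ this follows from $xe^{it\Delta}=e^{it\Delta}(x-2it\n)$. The general case follows by interpolation.

\begin{lem}\label{l:fredholm}
The spectrum of $\cL$ in $\{\re\ld>-m/4\}$ consists of isolated eigenvalues with finite dimensional eigenspaces. If $\mu>0$ and the line $\re\ld=\mu$ contains no eigenvalue, then $(\ld-\cL)^{-1}$ is uniformly bounded on that line.
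\end{lem}

\begin{proof}
Put $G(\ld)=\cV(\ld-\cL_0)^{-1}$, so that $\ld-\cL=(1-G(\ld))(\ld-\cL_0)$. The resolvent of $\cL_0$ maps $L^2$ to $H^2_{loc}$ and $\cV$ decays, so $G(\ld)$ is compact. It is small for large $\re\ld$. The first claim follows from the analytic Fredholm theorem.

For $s>0$ the kernel of (\ref{e:group}) is continuous in $s$ and in both space variables. Approximating $\cV$ by compactly supported potentials, we see that $\cV e^{s\cL_0}\cV$ is norm continuous for $s>0$. By the Riemann--Lebesgue lemma,
\[
\cV(\ld-\cL_0)^{-1}\cV=\int_0^\infty e^{-\ld s}\,\cV e^{s\cL_0}\cV\,ds
\]
tends to $0$ in norm as $\ld\to\infty$ along the line. So does $G(\ld)^2$. The second claim now follows from $(1-G)^{-1}=(1+G)(1-G^2)^{-1}$.
\end{proof}

\section{Proof of Non-uniqueness}\label{s:proof}

\subsection{Outline of the proof}

We first find a spiral for which $\cL$ has an eigenvalue $\ld$ with $\re\ld>0$. If $V$ is an eigenfunction, the real part of $t^\ld V(x/\sqrt t)$ solves the linearized equation and vanishes at $t=0$.

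The remaining steps apply to any spiral. We truncate it to an approximate solution $v$ of finite energy with initial value (\ref{e:data}). We then invert $\p_s-\cL$ on functions which decay like $e^{\mu s}$ as $s\to-\infty$, for a small $\mu>0$, and show that the inverse gains one derivative. This lets us solve (\ref{e:z}) by contraction. When $\mu<\re\ld$, a multiple of the unstable mode can be added without changing the initial map, and this gives the family $u_\ep$.

\subsection{Construction of an unstable spiral}

Let $\theta$ be the signed arc length from $o$ along the geodesic $\{w\in\Real\}$. On this geodesic $h(\theta)=\cos\theta$ and $\Phi'(\theta)=\sin\theta$ if $\ka=1$, while $h(\theta)=\cosh\theta$ and $\Phi'(\theta)=\sinh\theta$ if $\ka=-1$. Fix $\theta_0>0$, with $\theta_0<\pi$ if $\ka=1$, and let $\theta(\rho)$ solve
\begin{equation}\label{e:pendulum}
\theta''+\frac{m-1}\rho\theta'+\Phi'(\theta)=0,\qquad\theta(0)=\theta_0,\quad\theta'(0)=0.
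\end{equation}
This will be the limit of the rescaled profiles as $\be\to\infty$.

The function $\cH_\infty=\frac12\theta'^2+\Phi(\theta)$ is non-increasing, and $\int^\infty\theta'^2\,d\rho/\rho<\infty$. We claim that
\begin{equation}\label{e:decay}
\cH_\infty(\rho)\to0\qquad\text{as }\rho\to\infty.
\end{equation}
Indeed, if $\rho_n\to\infty$, a subsequence of $\theta(\rho_n+\cdot)$ converges in $C^1_{loc}$ to a solution of $\theta''+\Phi'(\theta)=0$ with energy $\lim\cH_\infty$. If this energy were positive, the limit would not be constant, because $\Phi$ has no critical value in $(0,\Phi(\theta_0)]$. Then $\liminf_{\rho\to\infty}\int_\rho^{\rho+1}\theta'^2>0$, which contradicts the integrability above.

Regard $\theta$ as a radial function on $\Real^m$ and define
\[
\cL_\infty z=i\big(\Delta+h(\theta)\big)z+\frac{i\ka}2\theta'^2(z-\bar z).
\]

\begin{lem}\label{l:standing}
If $\ka=1$ and $\theta_0$ is close to $\pi$, or if $\ka=-1$, $m\le9$ and $\theta_0$ is large, then $\cL_\infty$ has an eigenvalue $\ld_0>0$.
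\end{lem}

\begin{proof}
\emph{Step 1: a criterion.} Put $W=\theta'^2$, $L_1=-\Delta-h(\theta)$ and $L_2=L_1-\ka W$. For real $z_1,z_2$ we have $\cL_\infty(z_1+iz_2)=L_2z_2-iL_1z_1$. Let $A=L_1$ if $\ka=1$ and $A=L_2$ if $\ka=-1$, so that the other operator is $A-W$. Set $(\xi_1,\xi_2)=(z_1,-z_2)$ in the first case and $(\xi_1,\xi_2)=(z_2,z_1)$ in the second. The eigenvalue equation becomes
\begin{equation}\label{e:system}
A\xi_1=\ld\xi_2,\qquad(A-W)\xi_2=-\ld\xi_1 .
\end{equation}
For $\ld>0$ consider the Birman--Schwinger operator
\[
B_\ld=W^{1/2}\frac{A}{A^2+\ld^2}W^{1/2}.
\]
It is self-adjoint, compact by (\ref{e:decay}), and norm continuous in $\ld$. It tends to $0$ as $\ld\to\infty$. If $B_\ld\varphi=\varphi\ne0$, then
\[
\xi_1=\ld(A^2+\ld^2)^{-1}W^{1/2}\varphi,\qquad\xi_2=A(A^2+\ld^2)^{-1}W^{1/2}\varphi
\]
is a nonzero solution of (\ref{e:system}). By the intermediate value theorem applied to the top of the spectrum of $B_\ld$, it suffices to find $\ld>0$ and $\varphi$ with
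\begin{equation}\label{e:test}
\langle B_\ld\varphi,\varphi\rangle>\norm\varphi_{L^2}^2 .
\end{equation}

\emph{Step 2: limiting operators.} We show that, after a translation or a dilation, the potentials in $A$ and $W$ converge boundedly and locally uniformly as $\theta_0\to\pi$, respectively $\theta_0\to\infty$. The limits $\hat A$ and $\hat W$ will have two properties:
\begin{enumerate}
\item[(i)] $\hat A\varphi_0=0$ for a positive function $\varphi_0$ with $\n\log\varphi_0$ bounded;
\item[(ii)] the form of $\hat A-\hat W$ is negative definite on a two dimensional subspace of $H^2$.
\end{enumerate}

Let $\ka=1$, and let $\rho_0$ be the first point where $\theta=\pi/2$. It exists by (\ref{e:decay}), and $\rho_0\to\infty$ as $\theta_0\to\pi$. On $[0,\rho_0]$ we have $-2\le\theta'\le0$. So for fixed $L$,
\[
0\le\cH_\infty(L)-\cH_\infty(\rho_0)=\int_L^{\rho_0}\frac{m-1}\rho\theta'^2d\rho\le\frac{(m-1)\pi}L .
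\]
Since $\cH_\infty(L)\to2$ for every $L$, we get $\cH_\infty(\rho_0)\to2$. Hence $\theta(\rho_0+\cdot)$ converges in $C^1_{loc}$ to a translate of the pendulum separatrix $-2\arctan\sinh$. On the separatrix $\cos\theta=2\sech^2-1$ and $\theta'^2=4\sech^2$. Moving the origin along the $y_1$-axis accordingly, we obtain
\[
\hat A=-\Delta+1-2\sech^2y_1,\qquad\hat W=4\sech^2y_1 .
\]
Property (i) holds with $\varphi_0=\sech y_1$. Since $(\hat A-\hat W)\sech^2y_1=-3\sech^2y_1$, property (ii) follows on multiplying $\sech^2y_1$ by slowly varying functions of $y_2,\dots,y_m$.

Let $\ka=-1$, and put $\ell^2=2e^{-\theta_0}$. As $\theta_0\to\infty$, the function $\theta(\ell\rho)-\theta_0$ converges in $C^1_{loc}$ to the radial solution of
\[
\Delta\vartheta+e^\vartheta=0,\qquad\vartheta(0)=0.
\]
The monotonicity of $\cH_\infty$ gives $\ell^2\cosh\theta\le2$ and $\ell^2\theta'^2\le4$. So after dilation $\ell^2A$ and $\ell^2W$ converge to
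\[
\hat A=-\Delta-e^\vartheta+\vartheta'^2,\qquad\hat W=\vartheta'^2 .
\]
Note that $B_\ld$ is unchanged when $A$, $W$ and $\ld$ are all multiplied by $\ell^2$. Property (i) holds with $\varphi_0=e^\vartheta$. It is classical that $\rho^2e^\vartheta\to2(m-2)$ as $\rho\to\infty$ \cite{JL}. For $3\le m\le9$ this limit exceeds the sharp Hardy constant $(m-2)^2/4$. Thus $-\Delta-e^\vartheta$ has negative directions supported in disjoint large annuli, which proves (ii).

\emph{Step 3: the test function.} By (i), $\langle\hat A\xi,\xi\rangle=\norm{\n\xi-\xi\n\log\varphi_0}^2_{L^2}$. So $\hat A\ge0$, and its kernel has dimension at most one. By (ii) there is $\xi\perp\ker\hat A$ with $\langle\hat A\xi,\xi\rangle<\langle\hat W\xi,\xi\rangle$. After a spectral truncation we may assume that $\xi$ has compact spectral support in $(0,\infty)$. Put $\varphi=\hat W^{1/2}\xi$, and form $\hat B_\ld$ from $\hat A$ and $\hat W$. The Cauchy--Schwarz inequality gives
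\[
\norm\varphi_{L^2}^4=\langle\xi,\hat W^{1/2}\varphi\rangle^2\le\big\langle(\hat A+\ld^2\hat A^{-1})\xi,\xi\big\rangle\,\langle\hat B_\ld\varphi,\varphi\rangle .
\]
For small $\ld$ the first factor on the right is less than $\norm\varphi_{L^2}^2$, so (\ref{e:test}) holds for $\hat B_\ld$. The convergence in Step 2 implies strong resolvent convergence, and hence $B_\ld\to\hat B_\ld$ strongly. Therefore (\ref{e:test}) holds for $\theta_0$ as in the statement.
\end{proof}

Fix such a $\theta_0$. Let $U$ be the profile which starts at the point $\theta=\theta_0$, and take $\ee(0)=\p_\theta$. By (\ref{e:H}) we have $\Phi(c)\le\Phi(\theta_0)$ for all $\be>0$, so $u_*$ is a spiral.

\begin{lem}\label{l:unstable}
For all large $\be$, the operator $\cL$ of this spiral has an eigenvalue with positive real part. Moreover $c\to0$ as $\be\to\infty$.
\end{lem}

\begin{proof}
The curve $U_\be(\rho)=U(\rho/\sqrt\be)$ solves
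\[
\n_\rho U_\be'+\frac{m-1}\rho U_\be'=\frac\rho{2\be}JU_\be'-\grad\Phi(U_\be).
\]
As $\be\to\infty$ it converges in $C^1_{loc}$ to the solution of (\ref{e:pendulum}), and $q_\be(\rho)=\be^{-1/2}q(\rho/\sqrt\be)$ converges locally uniformly to $\theta'/2$. The function $2|q_\be|^2+\Phi(U_\be)$ is non-increasing by (\ref{e:H}). Together with (\ref{e:decay}), this shows that $q_\be\to\theta'/2$ and $h(U_\be)\to h(\theta)$ uniformly on $[0,\infty)$. It also shows that $c\to0$.

After the same dilation, $\be^{-1}\cL=S_\be+\cV_\be$, where
\[
S_\be=\frac1{2\be}y\cdot\n+i(\Delta+1),\qquad\cV_\be z=i(h(U_\be)-1)z+2i\ka\big(|q_\be|^2z-q_\be^2\bar z\big).
\]
Likewise $\cL_\infty=S_\infty+\cV_\infty$ with $S_\infty=i(\Delta+1)$. We have shown that $\cV_\be\to\cV_\infty$ in norm, and the coefficients of $\cV_\infty$ vanish at infinity. Also $\norm{(\ld-S_\be)^{-1}}\le1/\re\ld$ for $\re\ld>0$.

We claim that $M_\be(\ld)=1-\cV_\be(\ld-S_\be)^{-1}$ converges in norm to $M_\infty(\ld)$, locally uniformly in $\{\re\ld>0\}$. Let $\be_n\to\infty$, $\ld_n\to\ld$, and $F_n\rightharpoonup F$ weakly in $L^2$. The functions $z_n=(\ld_n-S_{\be_n})^{-1}F_n$ are bounded in $L^2$, and in $H^2_{loc}$ by elliptic estimates. Any weak limit $z$ solves $(\ld-S_\infty)z=F$. Hence $\cV_{\be_n}z_n\to\cV_\infty(\ld-S_\infty)^{-1}F$ strongly. The functions $\cV_\infty(\ld_n-S_\infty)^{-1}F_n$ have the same strong limit. Since the sequences were arbitrary, the claim follows.

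By Lemma~\ref{l:standing}, $M_\infty(\ld_0)$ has a kernel. By the analytic Fredholm theorem, $M_\infty$ is invertible on the boundary of a small closed disc in $\{\re\ld>0\}$ centered at $\ld_0$. So $M_\be^{-1}$ is uniformly bounded on this circle for large $\be$. Suppose $M_\be$ were invertible on the whole disc along a sequence $\be\to\infty$. The maximum principle would bound $M_\be(\ld_0)^{-1}$ uniformly, and $M_\infty(\ld_0)$ would be injective, a contradiction. Thus $\be^{-1}\cL$ has spectrum in the disc for all large $\be$. By Lemma~\ref{l:fredholm} this spectrum consists of eigenvalues.
\end{proof}

\subsection{Truncation of a spiral}\label{s:trunc}

From here to the end of Section~\ref{s:reg}, $u_*$ is any fixed spiral, and $u_0$ is given by (\ref{e:data}) with its parameters $\be$ and $c$. Constants may depend on the spiral.

\begin{lem}\label{l:trunc}
There are $T_0\in(0,1)$, a smooth radial map $v$ on $(0,T_0]\times\Real^m$ with bounded image, and a frame $\ee$ as in Section~\ref{s:frame}, such that:
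\begin{enumerate}
\item[(a)] $v=o$ for $r\ge3$, and $v\in C([0,T_0],\sS)$ with $v(0)=u_0$;
\item[(b)] $f$ is supported in $1\le r\le3$, and $tf=\cO(t^{m/2})$;
\item[(c)] $\sqrt t\,\pp=\cO(\y^{-1})$, and $t\dv\pp$, $tp_0$ and $ta$ are $\cO(1)$;
\item[(d)] $t(a-a_*)$, $t(|p|^2-|p_*|^2)$ and $t(p^2-p_*^2)$ are $\cO(t^{1/2}\y^{-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
For $r\ge1/2$ and small $t$, put $w_0=\cT u_0$, $w_1=t^{-i\be}R(\rho)$ and $\eta(x)=\chi(2x)$. Then $u_*=w_0+w_1$ for $1/2\le r\le2$. Define
\[
v=u_*\quad(r\le1),\qquad v=w_0+\eta w_1\quad(r\ge1/2).
\]
On $\Sigma$, the function $w_0$ is smooth up to $t=0$, and $\cE(w_0)=\cO(t^m)$. By Lemma~\ref{l:tail}, $w_1=\cO(t^{m/2})$ and $\n_xw_1=\cO(t^{m/2-1})$. In particular $\n_xv=\cO(1)$ on $\Sigma$. For $1\le r\le2$, the terms $\p_tw_1$ and $\Delta w_1$ cancel in
\[
\cE(v)-\eta\,\cE(w_0+w_1)-(1-\eta)\cE(w_0).
\]
What remains is a smooth function of $(t,x,w_1,\n_xw_1)$ which vanishes when $w_1$ and $\n_xw_1$ do. Since $\cE(w_0+w_1)=0$ there, and $v=w_0$ for $r\geq2$, we get $\cE(v)=\cO(t^{m/2-1})$ on $\Sigma$.

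First take $\ee=\ee_*$ for $r\le1$, and extend it by radial parallel transport. By (\ref{e:phase}) and (\ref{e:integrate}), $\phi-\phi_*=\cO(1)$ on $\Sigma$. Hence $e^{i\phi}=\cO(1)$, $p=\cO(1)$ and $f=\cO(t^{m/2-1})$ there. Next apply (\ref{e:curv}) and (\ref{e:integrate}) to
\[
(a+2\ka|p|^2)-(a_*+2\ka|p_*|^2).
\]
With (\ref{e:star}), this gives $a+\ga/t=\cO(1)$ on $\Sigma$. For $r\ge3$, (\ref{e:curv}) shows that $a+\ga/t$ is a function $\omega(t)$ of time only, and $\omega=\cO(1)$.

Now replace $\ee$ by $\exp(-i\int_0^t\omega)\,\ee$. This subtracts $\omega$ from $a$, and multiplies $p_j$ and $f$ by $1+\cO(t)$. Statements (b) and (c) follow, using $p_0=i\dv\pp-f$. For $r\le1$ the three quantities in (d) are $\cO(t)$, and $t^{1/2}\le C\y^{-1}$. For $r\ge1/2$ the functions $ta+\ga$, $t|p|^2$, $tp^2$ and their starred versions are all $\cO(\y^{-2})$, and $\y^{-1}\le2t^{1/2}$. This proves (d).

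It remains to prove (a). Fix a large $\rho_1$. On $\{\rho\ge\rho_1,\ r\le2\}$ we have $v=t^{-i\be}(Q_0+\eta R)$. Let $v^\flat$ be the map obtained by replacing $\eta$ with $\chi(y/\rho_1)$ in this formula. Then $v^\flat-o$ is supported in $r\le3$, and $|\n_x^lv^\flat|\le C_lr^{-l}$. Its dyadic piece at $r\approx2^{-n}$ has $H^\si$ norm $O(2^{-n(m/2-\si)})$. So $v^\flat(t)-o$ is bounded in $H^\si$ for each $\si<m/2$. So is $v(t)-v^\flat(t)=\cO(\y^{-m})$, by (\ref{e:Hs}). Finally $v(t)\to u_0$ pointwise away from the origin, hence in $L^2$. Interpolation gives (a).
\end{proof}

Put $P=\p_s-\cL$. With this $v$, equation (\ref{e:z}) multiplied by $t$ becomes
\begin{equation}\label{e:main}
Pz=tf+\cW z+t\cN(z).
\end{equation}
By (d), $\cW z$ is a combination of $z$ and $\bar z$ with coefficients $\cO(t^{1/2}\y^{-1})$. By (b),
\begin{equation}\label{e:error}
\norm{\y^\si Z^\al(tf)}_{L^2(dy)}\le C_{\al,\si}\,e^{(m-2\si)s/4}.
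\end{equation}

\subsection{Estimate of the linear equation}

Let $\mu\ge0$, and let $I$ be $\Real$ or a half-line $(-\infty,s_0]$. For functions of $(s,y)\in I\times\Real^m$ define
\[
\norm F=\norm{e^{-\mu s}F}_{L^2(ds\,dy)},\qquad\norm F_{j,\si}=\sum_{|\al|\le j}\norm{\y^\si Z^\al F},\qquad\norm F'_{j,\si}=\sum_{|\al|\le j}\norm{\y^\si Z_0^\al F}.
\]
Put $P_0=\p_s-\cL_0$. Both $P_0$ and $P$ commute with $Z_0^\al$. The derivatives $D_j$ are recovered by ellipticity.

\begin{lem}\label{l:elliptic}
If $P_0z=F$ or $Pz=F$, then $\norm z_{j,\si}\le C(\norm z'_{j,\si}+\norm F_{j,\si})$.
\end{lem}

\begin{proof}
Let $\Lambda=\y^{-2}\cL_0$ or $\Lambda=\y^{-2}\cL$, respectively. Dilate the ball of radius $\langle y_0\rangle^{-1}$ about $y_0$ to the unit ball. Then $\Lambda$ becomes an elliptic operator whose ellipticity constant and coefficients, with all their derivatives, are controlled uniformly in $y_0$. Summing interior estimates over a cover with bounded overlap gives
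\begin{equation}\label{e:elliptic}
\sum_{|\al|\le n+2}\norm{\y^\si D^\al\xi}\le C\norm{\y^\si\xi}+C\sum_{|\al|\le n}\norm{\y^\si D^\al\Lambda\xi}.
\end{equation}
We apply this to $\xi=Z_0^{\al'}z$, for which $\Lambda\xi=\y^{-2}(\p_s\xi-Z_0^{\al'}F)$. To estimate $D^\al\xi$ with $|\al|\ge1$ and $|\al|+|\al'|\le j$, take $n=\max\{|\al|-2,0\}$. The derivatives of $z$ on the right then have order at most $j$ and contain fewer than $|\al|$ factors $D_i$. The lemma follows by induction on $|\al|$.
\end{proof}

\begin{lem}\label{l:free}
Suppose $\norm z<\infty$ and $P_0z=F$. Then, for $0\le\si<m/2$,
\begin{align}
\norm z_{j,\si}&\le C\norm F_{j+m,\si},\label{e:free1}\\
\norm z_{j,0}+\norm{Dz}_{j,0}&\le C\norm F_{j,1}.\label{e:free2}
\end{align}
\end{lem}

\begin{proof}
Since $\norm z<\infty$, $\mu\geq0$ and the group (\ref{e:group}) decays, we may start Duhamel's formula at $s=-\infty$:
\[
Z_0^\al z(s)=\int_0^\infty e^{s'\cL_0}Z_0^\al F(s-s')\,ds'.
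\]
Young's inequality gives $\norm z'_{j,0}\le C\norm F_{j,0}$ and, by (\ref{e:weighted}), $\norm z'_{j,\si}\le C\norm F_{j+m,\si}$. Lemma~\ref{l:elliptic} now gives (\ref{e:free1}) and the bound for $\norm z_{j,0}$.

To bound $\norm{Dz}_{j,0}$, we must estimate $D^\al Z_0^{\al'}z$ for $|\al|\ge1$ and $|\al|+|\al'|\le j+1$. If $|\al|\ge2$, (\ref{e:elliptic}) bounds it by $C(\norm z_{j,0}+\norm F_{j,0})$. Since $Z_0^{\al'}$ commutes with $P_0$, the case $|\al|=1$ reduces to
\begin{equation}\label{e:smoothing}
\norm{Dz}\le C\norm{\y F}.
\end{equation}

We use the inhomogeneous local smoothing estimate (\cite{KPV}; see \cite[Chapter 4]{LP}). It states that $\tilde z=\int_{-\infty}^te^{i(t-t')\Delta}\tilde F(t')\,dt'$ satisfies
\begin{equation}\label{e:KPV}
\norm{\p_{x_l}\tilde z}_{L^\infty_{x_l}L^2}\le C\norm{\tilde F}_{L^1_{x_l}L^2},
\end{equation}
where the $L^2$ norms are taken in $t$ and the other space variables. The equation $P_0z=F$ is equivalent to $(\p_t-i\Delta_x)\tilde z=\tilde F$, with $\tilde z=t^{-i\ga}z$ and $\tilde F=t^{-1-i\ga}F$. Also $ds\,dy=t^{-1-m/2}dt\,dx$.

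Suppose $F$ is supported in $n\le s\le n+1$. Then $z=0$ for $s<n$. Since $\int\langle x_l/\sqrt t\rangle^{-2}dx_l=\pi\sqrt t$, H\"older's inequality in $x_l$ gives
\begin{align*}
\norm{\tilde F}_{L^1_{x_l}L^2}&\le Ce^{(m-1)n/4}\norm{\y F}_{L^2(ds\,dy)},\\
\norm{D_lz}_{L^2([n',n'+1]\times\Real^m)}&\le Ce^{-(m-1)n'/4}\norm{\p_{x_l}\tilde z}_{L^\infty_{x_l}L^2}.
\end{align*}
By (\ref{e:KPV}), the map $\y F\mapsto Dz$ from the $n$-th unit interval to the $n'$-th has norm at most $Ce^{-(m-1)(n'-n)/4}$ for $n'\ge n$. It vanishes for $n'<n$. Summing by Young's inequality, with $\mu\ge0$, gives (\ref{e:smoothing}).
\end{proof}

Now take $I=\Real$, and fix $\mu\in(0,1/4)$ such that $\cL$ has no eigenvalue with real part $\mu$. By Lemma~\ref{l:fredholm} this excludes only countably many values. Let $k=4m^2$, and let $X$ be the Banach space with norm
\[
\norm z_X=\norm z_{k,0}+\norm{Dz}_{k,0}+\norm z_{k-m,1}.
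\]

\begin{lem}\label{l:inverse}
If $\norm F_{k,1}<\infty$, the equation $Pz=F$ has a unique solution $z=P^{-1}F$ in $X$, and $\norm z_X\le C\norm F_{k,1}$.
\end{lem}

\begin{proof}
Take the Fourier transform of $e^{-\mu s}z$ in $s$. By Lemma~\ref{l:fredholm} and Plancherel's theorem there is a unique solution with $\norm z<\infty$, and $\norm z\le C\norm F$. By uniqueness, the solution operator preserves $\Real^2$-valued functions and commutes with rotations and with translations in $s$. Hence $\norm z'_{k,0}\le C\norm F'_{k,0}$, and Lemma~\ref{l:elliptic} gives $\norm z_{k,0}\le C\norm F_{k,0}$. Since $\cV=\cO(\y^{-2})$, we get $\norm{\cV z}_{k,1}\le C\norm F_{k,0}$. Now apply Lemma~\ref{l:free} to $P_0z=F+\cV z$, with $\si=1<m/2$.
\end{proof}

\subsection{Estimate of the nonlinear terms}

We first note the pointwise bound
\begin{equation}\label{e:pointwise}
|Z^\al z|\le Ce^{\mu s}\y^{-m/2}\norm z_X,\qquad|\al|\le k-2m.
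\end{equation}
For bounded $y$ this is the Sobolev inequality in $\Real^{1+m}$, since $m>(m+1)/2$. For $\rho_1\geq2$, consider the set where $|s-s_1|<1$ and $|\rho-\rho_1|<1/\rho_1$. Its volume is comparable to $\rho_1^{m-2}$. The coordinates $s-s_1$, $\rho_1(\rho-\rho_1)$ and $y/\rho$ identify it with the fixed manifold $(-1,1)^2\times\mathbb S^{m-1}$, and derivatives on this manifold are controlled by the $Z^\al$, uniformly in $\rho_1$. The Sobolev inequality there gives a factor $\rho_1^{1-m/2}$. The weight in $\norm z_{k-m,1}$ gives a further factor $\rho_1^{-1}$. This proves (\ref{e:pointwise}).

Let $s_0<\log T_0-1$. Let $\psi(s)=\psi_0(s-s_0)$, where $\psi_0$ is a fixed smooth function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Define
\[
\cF(z)=\psi\cdot\big(tf+\cW z+t\cN(z)\big).
\]

\begin{lem}\label{l:nonlinear}
For $s_0$ sufficiently negative, $P^{-1}\cF$ is a smooth map from the unit ball of $X$ to $X$, and
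\[
\norm{P^{-1}\cF(0)}_X\le Ce^{(1/4-\mu)s_0},\qquad\norm{P^{-1}\cF(z)-P^{-1}\cF(z')}_X\le Ce^{\mu s_0}\norm{z-z'}_X,
\]
with $C$ independent of $s_0$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:inverse} it suffices to estimate $\cF$ in $\norm\cdot_{k,1}$. The first inequality follows from (\ref{e:error}) with $\si=1$. Also $\norm{\psi\cW z}_{k,1}\le Ce^{s_0/2}\norm z_{k,0}$.

In (\ref{e:N}), substitute $\sqrt t\,\n_x=\y D$ and expand $(1+\ka|z|^2)^{-1}$ in a geometric series. Then $t\cN(z)$ is a sum of monomials $b\,z_1\cdots z_n$ with $n\ge2$, a bounded number for each $n$. Each $z_i$ is one of $z$, $\bar z$, $D_lz$, and $b$ belongs to a fixed finite set of functions. By Lemma~\ref{l:trunc}(c), $b=\cO(1)$ if $n=2$ and $b=\cO(\y^2)$ if $n\ge3$.

Apply at most $k$ vector fields to such a monomial. At most one factor $z_i$ receives more than $k/2$ of them. We estimate the factor with the most derivatives in $\norm\cdot$, and the others by (\ref{e:pointwise}), which applies because $k/2+1\le k-2m$. Including the weight $\y$ in the norm, the resulting power of $\y$ is at most $1-m/2$ for $n=2$, and at most $3-m$ for $n\ge3$. Neither is positive. So the real $n$-linear map defined by $\psi b\,z_1\cdots z_n$ is bounded from $X^n$ to $\norm\cdot_{k,1}$, with norm at most $Cn^k(Ce^{\mu s_0})^{n-1}$. Summing over $n$ gives smoothness and the second inequality.
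\end{proof}

Consequently, suppose that $s_0$ is sufficiently negative, $P\zeta=0$ and $\norm{\psi\zeta}_X\le1/4$. Then the equation
\begin{equation}\label{e:fixed}
z=\psi\zeta+P^{-1}\cF(z)
\end{equation}
has a unique solution in the open unit ball of $X$. This solution satisfies (\ref{e:main}) for $s\le s_0$, where $|z|<1/2$ by (\ref{e:pointwise}).

\subsection{Regularity and conservation of energy}\label{s:reg}

\begin{lem}\label{l:solution}
Suppose in addition that $\p_s^j(\psi\zeta)\in X$ for all $j$. Let $z$ solve (\ref{e:fixed}), and let $T=e^{s_0}$. Then $u=g(z)$ is a solution of (\ref{e:sch}) in $C([0,T],\sS)$ with initial map $u_0$. It is smooth for $t>0$ and satisfies (\ref{e:props}).
\end{lem}

\begin{proof}
\emph{Smoothness.} We use Angenent's parameter argument \cite{A}. The translate $z(\cdot+d)$ solves (\ref{e:fixed}) with $\psi\zeta$, $\psi tf$ and all coefficients translated by $d$. Since their bounds hold for all $s$-derivatives, the translated equation depends smoothly on $d$. By the implicit function theorem it has a locally unique solution, which is a smooth function of $d$ near $0$. Translation is strongly continuous on $X$, so this solution is $z(\cdot+d)$. Hence $\p_s^jz\in X$ for all $j$.

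The equation expresses $\Delta z$ smoothly in terms of $z$, $\n z$ and $\p_sz$. If all $\p_s^jz$ are locally in $C^{n,1/2}_y$ for some $n\geq1$, Schauder estimates therefore place them locally in $C^{n+1,1/2}_y$. So $z$ is smooth, and $u$ is a smooth solution for $0<t\le T$. By (\ref{e:pointwise}),
\[
|\n u|\le C(|\n_xz|+|\pp|)\le Ct^{-1/2}.
\]

\emph{Sobolev regularity.} In this step the norms are taken with $I=(-\infty,s_0]$ and $\mu=0$. Every term in (\ref{e:N}) has an undifferentiated factor $z$ or $\bar z$. So (\ref{e:main}) can be written as
\[
P_0z=tf+b_1z+b_2\bar z,
\]
where, by (\ref{e:pointwise}), $|Z^\al b_i|\le C\y^{-1}$ for $|\al|\le k-2m-1$. Suppose $\norm z_{j,\si}<\infty$ with $m\le j\le k-2m-1$. Then (\ref{e:error}) and (\ref{e:free1}) give $\norm z_{j-m,\si'}<\infty$ whenever $0\le\si'\le\si+1$ and $\si'<m/2$. We start from $j=k-2m-1$ and $\si=1$. After at most $m/2$ steps we obtain $\norm z_{m+1,\si}<\infty$ for every $\si<m/2$.

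By the Sobolev inequality in $s$, the function $z(s)$ is bounded and continuous in the norm $|\cdot|_\si$. Regard $g$ as a $3\times3$ matrix. It is bounded, and Lemma~\ref{l:trunc}(c) gives $g^{-1}Zg=\cO(1)$ for each of our vector fields $Z$. Thus $g=\cO(1)$. Since $u-v=g(z)-g(0)$, (\ref{e:pointwise}) gives $|u-v|_\si\le C|z|_\si$. By (\ref{e:Hs}),
\[
\norm{u(t)-v(t)}_{H^\si}\le Ct^{(m-2\si)/4},\qquad0\le\si<m/2.
\]
Together with Lemma~\ref{l:trunc}(a), this shows that $u\in C([0,T],\sS)$ and $u(0)=u_0$.

\emph{Energy.} For $t>0$ we have $\p_t\frac12|\n u|^2=\dv\langle\p_tu,\n u\rangle$, because $\langle\p_tu,\tau(u)\rangle=0$. The functions $\pp$ and $p_0$ vanish for $r\geq3$, and $\norm z_{1,1}<\infty$. Hence $\n u$ and $\langle x\rangle^{-1}\p_tu$ belong to $L^2([t_1,T]\times\Real^m)$ for each $t_1>0$. Multiply the identity by $\chi(x/L)$ and integrate. The flux term tends to $0$ as $L\to\infty$, so $E(u(t))$ is constant on $(0,T]$. Since $u(t)\to u_0$ in $H^1$, the constant is $E(u_0)$.
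\end{proof}

\subsection{Non-uniqueness}

\begin{proof}[Proof of Theorem~\ref{t:main1}]
Take the spiral of Lemma~\ref{l:unstable}. Let $\cL V=\ld V$ with $V\ne0$ and $\nu:=\re\ld>0$, and choose $V$ real if $\ld$ is real. In the construction above, take $\mu<\min\{\nu,1/4\}$. Put
\[
\zeta(s,y)=\re\big(e^{\ld s}V(y)\big),
\]
where the real part refers to the complexification. Then $\zeta\neq0$ and $P\zeta=0$.

The eigenspace is finite dimensional and invariant under rotations, so all angular derivatives of $V$ lie in $L^2$. Hence $\norm\zeta'_{j,0}<\infty$ on $I=(-\infty,0]$ for all $j$. Lemma~\ref{l:elliptic} gives $\norm\zeta_{j,0}<\infty$. Then (\ref{e:free1}), applied to $P_0\zeta=\cV\zeta$, gives $\norm\zeta_{j,1}<\infty$ for all $j$. The same holds for $\im(e^{\ld s}V)$, so $\y Z^\al V\in L^2$ for all $\al$. In particular $\p_s^j(\psi\zeta)\in X$ for all $j$. Since $e^{-\nu s}\zeta$ is periodic or constant in $s$, we have
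\begin{equation}\label{e:mode}
C^{-1}e^{(\nu-\mu)s_0}\le\norm{e^{-\mu s}\zeta}_{L^2((-\infty,s_0]\times\Real^m)}\le\norm{\psi\zeta}_X\le Ce^{(\nu-\mu)s_0},
\end{equation}
with $C$ independent of $s_0$.

Let $s_0$ be sufficiently negative. For $\ep\in[0,1]$, let $z_\ep$ be the solution of (\ref{e:fixed}) with $\ep\zeta$ in place of $\zeta$. By Lemma~\ref{l:solution}, the maps $u_\ep=g(z_\ep)$ are solutions with the stated regularity and the same initial map $u_0$. Lemma~\ref{l:nonlinear} gives $\norm{z_\ep-z_{\ep'}}_X\le2|\ep-\ep'|\norm{\psi\zeta}_X$, and then
\[
\norm{z_\ep-z_{\ep'}-(\ep-\ep')\psi\zeta}_X\le Ce^{\mu s_0}|\ep-\ep'|\,e^{(\nu-\mu)s_0}.
\]
If $\ep\ne\ep'$ and $z_\ep=z_{\ep'}$ for $s\le s_0$, this and (\ref{e:mode}) imply $1\le Ce^{\mu s_0}$. That is false once $s_0$ is sufficiently negative. So the $u_\ep$ are pairwise distinct. Finally $c\ne0$, since otherwise every $u_\ep$ would have zero energy and be equal to $o$.
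\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main2}]
Let $\be$, $c$, $T$ and $u_\ep$ be as in Theorem~\ref{t:main1}. By Lemma~\ref{l:profile}, there is a spiral on $\Sph$ with parameters $-\be$ and $\bar c$. Apply Sections~\ref{s:trunc}--\ref{s:reg} to it with $\zeta=0$. We obtain a solution $\tilde u\in C([0,T_1],\sS)$ with initial map $\bar c\,\chi|x|^{2i\be}=\overline{u_0}$. It is smooth for $t>0$ and satisfies (\ref{e:props}).

The reflection $w\mapsto\bar w$ is an isometry which reverses $J$. Hence it takes solutions to solutions once time is reversed. Define
\[
\hat u_\ep(t)=\begin{cases}\overline{\tilde u(T_1-t)},&0\le t\le T_1,\\ u_\ep(t-T_1),&T_1\le t\le T_2:=T_1+T.\end{cases}
\]
These maps belong to $C([0,T_2],\sS)$ and are smooth solutions for $t\ne T_1$. They therefore solve (\ref{e:LL}) in the sense of distributions on the whole interval. They conserve the energy and are pairwise distinct. Their common initial map $\overline{\tilde u(T_1)}$ is smooth and has bounded gradient.
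\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. 196 (2022), 415--455.

\bibitem{AS} F. Alouges and A. Soyeur, \emph{On global weak solutions for Landau--Lifshitz equations: existence and nonuniqueness}, Nonlinear Anal. 18 (1992), 1071--1084.

\bibitem{A} S. Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 91--107.

\bibitem{BIKT} I. Bejenaru, A. Ionescu, C. Kenig and D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. 173 (2011), 1443--1506.

\bibitem{CSU} N.-H. Chang, J. Shatah and K. Uhlenbeck, \emph{Schr\"odinger maps}, Comm. Pure Appl. Math. 53 (2000), 590--602.

\bibitem{DTZ} W. Ding, H. Tang and C. Zeng, \emph{Self-similar solutions of Schr\"odinger flows}, Calc. Var. Partial Differential Equations 34 (2009), 267--277.

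\bibitem{DW1} W. Ding and Y. Wang, \emph{Schr\"odinger flow of maps into symplectic manifolds}, Sci. China Ser. A 41 (1998), 746--755.

\bibitem{DW2} W. Ding and Y. Wang, \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A 44 (2001), 1446--1464.

\bibitem{DS} E. Dumas and F. Sueur, \emph{On the weak solutions to the Maxwell--Landau--Lifshitz equations and to the Hall-magneto-hydrodynamic equations}, Comm. Math. Phys. 330 (2014), 1179--1225.

\bibitem{GGM} P. Germain, T.-E. Ghoul and H. Miura, \emph{On uniqueness for the harmonic map heat flow in supercritical dimensions}, arXiv:1601.06601.

\bibitem{GSZ} P. Germain, J. Shatah and C. Zeng, \emph{Self-similar solutions for the Schr\"odinger map equation}, Math. Z. 264 (2010), 697--707.

\bibitem{GHLL} I. Glogi\'c, M. Hofmanov\'a, T. Lange and E. Luongo, \emph{Non-uniqueness of mild solutions to supercritical heat equations}, arXiv:2501.17032.

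\bibitem{GV} S. Guti\'errez and L. Vega, \emph{Self-similar solutions of the localized induction approximation: singularity formation}, Nonlinearity 17 (2004), 2091--2136.

\bibitem{HWY} T. Hou, Y. Wang and C. Yang, \emph{Nonuniqueness of Leray--Hopf solutions to the unforced incompressible 3D Navier--Stokes equation}, arXiv:2509.25116.

\bibitem{JS} H. Jia and V. \v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. 268 (2015), 3734--3766.

\bibitem{JL} D. Joseph and T. Lundgren, \emph{Quasilinear Dirichlet problems driven by positive sources}, Arch. Rational Mech. Anal. 49 (1973), 241--269.

\bibitem{KPV} C. Kenig, G. Ponce and L. Vega, \emph{Small solutions to nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 255--288.

\bibitem{Li} Z. Li, \emph{Global Schr\"odinger map flows to K\"ahler manifolds with small data in critical Sobolev spaces: high dimensions}, arXiv:1903.05551.

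\bibitem{LP} F. Linares and G. Ponce, \emph{Introduction to Nonlinear Dispersive Equations}, 2nd ed., Springer, 2015.

\bibitem{Mc} H. McGahagan, \emph{An approximation scheme for Schr\"odinger maps}, Comm. Partial Differential Equations 32 (2007), 375--400.

\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013), 249--365.

\bibitem{P} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. 330 (2014), 69--105.

\bibitem{Sh} I. Shimizu, \emph{On uniqueness for Schr\"odinger maps with low regularity large data}, arXiv:2003.00679.

\bibitem{SW} C. Song and Y. Wang, \emph{Uniqueness of Schr\"odinger flow on manifolds}, Comm. Anal. Geom. 26 (2018), 217--235.

\bibitem{SSB} P.-L. Sulem, C. Sulem and C. Bardos, \emph{On the continuous limit for a system of classical spins}, Comm. Math. Phys. 107 (1986), 431--454.

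\bibitem{TU} C.-L. Terng and K. Uhlenbeck, \emph{Schr\"odinger flows on Grassmannians}, in Integrable Systems, Geometry, and Topology, AMS/IP Stud. Adv. Math. 36, 2006, 235--256.

\bibitem{TZ} L. Tu and Y. Zhou, \emph{Low-regularity Schr\"odinger map flow on high-dimensional periodic domains}, arXiv:2606.12926.

\bibitem{V} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, I and II}, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{ZR} V. Zakharov and A. Rubenchik, \emph{Instability of waveguides and solitons in nonlinear media}, Sov. Phys. JETP 38 (1974), 494--500.

\end{thebibliography}

\end{document}
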